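\documentclass[reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{On the greatest prime factor of Lucas and Lehmer numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Stewart proved that the $n$-th term of a Lucas or Lehmer sequence has a prime factor larger than $n\exp(\log n/104\log\log n)$ when $n$ is large. We show that it has one larger than $n^2/(\log n)^{1/2+\varepsilon}$ for almost all $n$, and one larger than $n^2/(\log n)^{\varepsilon}$ for at least $x/(\log x)^{A(\varepsilon)}$ of the integers $n\le x$. Along the way we obtain a bound of order $\varphi(n)^2/\log n$ for every large $n$. These results are unconditional. Given a zero-free half-plane for Dedekind zeta functions, the bound for almost all $n$ becomes $n^2/(\log\log n)^{1+\varepsilon}$.
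\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\alpha$ and $\beta$ are complex numbers for which $(\alpha+\beta)^2$ and $\alpha\beta$ are non-zero integers and $\alpha/\beta$ is not a root of unity. The associated Lehmer number $\tilde u_n$ is $(\alpha^n-\beta^n)/(\alpha-\beta)$ for odd $n$ and $(\alpha^n-\beta^n)/(\alpha^2-\beta^2)$ for even $n$. When $\alpha+\beta$ is an integer, $\tilde u_n$ divides the Lucas number $(\alpha^n-\beta^n)/(\alpha-\beta)$. For $n>2$ the value $\Phi_n(\alpha,\beta)$ of the homogeneous cyclotomic polynomial is an integer which divides $\tilde u_n$. We write $P_n$ for its greatest prime factor. A lower bound for $P_n$ thus applies to Lucas numbers, to Lehmer numbers and to the integers $a^n-b^n$.

The theory of primitive divisors, which runs from Bang, Zsigmondy and Carmichael to Bilu, Hanrot and Voutier \cite{BHV}, gives $P_n\ge n-1$ for $n>30$. Stewart \cite{St}, settling problems of Schinzel and Erd\H{o}s, proved that
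\begin{equation}\label{stewart}
P_n>n\exp(\log n/104\log\log n)
\end{equation}
for large $n$. Bilu, Gun and Hong \cite{BGH} gave a uniform and explicit version. Recently Jaswal \cite{J} showed that $P_n>n^{3/2-\varepsilon}$ for almost all $n$, that is, for all $n$ outside a set of asymptotic density zero.

More is expected. In 1977 Stewart \cite{St2} conjectured, for real $\alpha$ and $\beta$, that
\begin{equation}\label{conj}
P_n\gg\varphi(n)^2 .
\end{equation}
For $a^n-b^n$, Murty and Wong \cite{MW} derived the lower bound $n^{2-\varepsilon}$ from the $abc$ conjecture. For $2^n-1$ and almost all $n$, Murata and Pomerance \cite{MP} derived the lower bound $n^{4/3}/\log\log n$ from the Generalized Riemann Hypothesis. We shall come within a small power of $\log n$ of \eqref{conj} without any hypothesis.

\begin{thm}\label{thm1}
Let $f(n)$ tend to infinity with $n$ and let $\varepsilon>0$.

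\textup{(i)} For almost all $n$,
$$P_n>\frac{n^2}{f(n)(\log n\log\log n)^{1/2}}.$$

\textup{(ii)} There is a number $A$, depending only on $\varepsilon$, such that for all large $x$ at least $x/(\log x)^A$ integers $n\le x$ satisfy
\begin{equation}\label{many}
P_n>n^2/(\log n)^{\varepsilon}.
\end{equation}

\textup{(iii)} There are positive numbers $c$ and $C$, effectively computable in terms of the discriminant of $\mathbb Q(\alpha/\beta)$, such that $P_n>c\,\varphi(n)^2/\log n$ for every $n>C$.
\end{thm}

Theorem 1 falls short of \eqref{conj}, which I have not been able to prove. The gap narrows under the following assumption.

\medskip
\noindent\textbf{Hypothesis Z.} \emph{There is a number $\vartheta<1$ such that no Dedekind zeta function has a zero with real part greater than $\vartheta$.}

\begin{thm}\label{thm2}
Let $f$ and $\varepsilon$ be as in Theorem 1.

\textup{(i)} Hypothesis Z implies that $P_n>n^2/(f(n)\log\log n)$ for almost all $n$.

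\textup{(ii)} The $abc$ conjecture implies that \eqref{many} may be replaced by $P_n>n^2(\log n)^{1-\varepsilon}$. Together with Hypothesis Z it implies that $P_n>n^2\log n/(f(n)\log\log n)$ for almost all $n$.
\end{thm}

The bounds in part (ii) exceed \eqref{conj}. Zero-free half-planes over number fields have recently been announced \cite{Liu}, and a proof of the $abc$ conjecture is reported in one version of \cite{BB}. I have checked neither, so both statements are treated as hypotheses. They are not used in Theorems 1 and 3.

As in \cite{St}, the main task is to limit the power to which a prime can divide $\Phi_n(\alpha,\beta)$. This is done in Lemmas 7 and 9, whose integer case reads as follows.

\begin{thm}\label{thm3}
Let $a>b>0$ be integers. There is an effectively computable absolute constant $C$ such that, for every prime $p\nmid ab$,
\begin{equation}\label{point}
\ord_p(a^{p-1}-b^{p-1})<C\log a\log p .
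\end{equation}
Further, for large $X$,
\begin{equation}\label{mean}
\sum_{p\le X,\ p\nmid ab}\ord_p(a^{p-1}-b^{p-1})\log p\ll_{a,b}X(\log X\log\log X)^{1/2}.
\end{equation}
\end{thm}

Theorem 2 of \cite{St} has $p\exp(-\log p/52\log\log p)$ in place of $C\log p$ in \eqref{point}. The bound given in \cite{J} for the sum in \eqref{mean} is $O(X^{3/2})$.

The proof of Lemma 7 retains Stewart's idea of bringing in many auxiliary numbers, but uses an interpolation determinant in the manner of Laurent instead of an estimate for linear forms in logarithms. Three of its ingredients are adapted from Pasten's work \cite{Pa} on the $abc$ conjecture, which builds on that of Zhang \cite{Zh}. These are exponents lying in a slab over a simplex, weighted vanishing conditions, and auxiliary numbers found by the box principle. We deduce non-vanishing from semistability, as Faltings and W\"ustholz \cite{FW} do, and the resulting inequality is akin to Moriwaki's arithmetic Bogomolov inequality \cite{Mo}.

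The additional observation is the following. Our determinant is a polynomial in $\alpha/\beta$, and when there are $m$ auxiliary variables, cyclotomic factors account for all but a proportion $1/(m+1)$ of the natural bound for its degree. We remove these factors and take $m$ of order $n\log n$.

Lemma 7 alone gives part (iii) of Theorem 1. For part (i) we combine it with Jaswal's density estimate. For the other statements we show that few primes of size about $n^2$ can serve as primitive divisors.

\section{Preliminary lemmas}

Dividing $\alpha$ and $\beta$ by the square root of the greatest common divisor of $(\alpha+\beta)^2$ and $\alpha\beta$ does not increase $P_n$ for $n>2$. So we assume that these integers are coprime, and that $|\alpha|\ge|\beta|$. Put $\gamma=\alpha/\beta$ and let $D$ be the discriminant of $\mathbb Q(\gamma)$. Since $\gamma+\gamma^{-1}$ is rational, $\gamma$ is either rational or quadratic with conjugate $\gamma^{-1}$. Its absolute logarithmic height satisfies $h(\gamma)\le\log|\alpha|$, and $\log|\alpha|$ exceeds a positive absolute constant; see \cite[\S\S2, 4]{St}.

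Call a prime $p$ \emph{regular} if it does not divide $2D\alpha\beta$. For such $p$ let $\wp$ be a prime ideal of $\mathbb Q(\gamma)$ above $p$, let $n_p$ be the order of $\gamma$ modulo $\wp$, and put
$$q_p=\ord_\wp(\gamma^{n_p}-1),\qquad \chi_p=\Bigl(\frac Dp\Bigr).$$
Neither $n_p$ nor $q_p$ depends on the choice of $\wp$. The Frobenius automorphism gives $\gamma^p\equiv\gamma^{\chi_p}\pmod\wp$, so $n_p$ divides $p-\chi_p$. Sums involving $n_p$ or $q_p$ are always over regular primes.

\begin{lem}
Let $n$ exceed a number which is effectively computable in terms of $D$. Then each regular prime $p$ with $n_p=n$ divides $\Phi_n(\alpha,\beta)$ exactly $q_p$ times, and
\begin{equation}\label{demand}
\sum_{n_p=n}q_p\log p\ge\tfrac13\varphi(n)\log|\alpha| .
\end{equation}
\end{lem}

\begin{proof}
If $n_p=n$ then $\wp$ divides no $\Phi_k(\gamma,1)$ with $k<n$, which gives the first assertion. By Lemma 6 of \cite{St2}, apart from a factor at most $n$, the integer $\Phi_n(\alpha,\beta)$ is composed of primes $p\equiv\pm1\pmod n$. Such a prime does not divide $2Dn$. Nor does it divide $\alpha\beta$, for then $\alpha$ and $\beta$ would have a common prime ideal factor. So $p$ is regular and $n_p=n$. Finally $\log|\Phi_n(\alpha,\beta)|\ge\frac12\varphi(n)\log|\alpha|$ by Lemma 7 of \cite{St}, and \eqref{demand} follows.
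\end{proof}

We need two sieve bounds. The first is the Brun--Titchmarsh inequality \cite[Theorem 3.8]{HR}.

\begin{lem}
If $1\le n<X$, a reduced residue class modulo $n$ contains fewer than $3X/(\varphi(n)\log(X/n))$ primes up to $X$.
\end{lem}

From now on $\ell$ denotes a prime.

\begin{lem}
Let $F$ be a multiplicative function with $0\le F(\ell^j)\le\nu$ for all prime powers $\ell^j$. Let $n\ge1$ and $\chi=\pm1$. For large $y$, the sum of $F(k)$ over those $k\le y$ for which $kn+\chi$ has no prime factor up to $y^{1/4}$ is
$$\ll_\nu\frac n{\varphi(n)}\,\frac y{(\log y)^2}\exp\Bigl(\sum_{\ell\le y}\frac{F(\ell)}\ell\Bigr).$$
\end{lem}

\begin{proof}
Suppose that $r(\ell)\le1$ non-zero classes are removed modulo each prime $\ell\le y$. By Theorem 1.1 of Pollack \cite{Po}, the sum of $F$ over the remaining integers up to $y$ is $\ll_\nu(y/\log y)\exp(\sum_{\ell\le y}(F(\ell)-r(\ell))/\ell)$. Remove the class $-\chi/n$ for each $\ell\le y^{1/4}$ not dividing $n$.
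\end{proof}

The next lemma supplies the auxiliary numbers. For an algebraic integer $\rho$, let $\|\rho\|$ be the largest absolute value of its conjugates.

\begin{lem}
Let $K$ be a number field of degree $d$ and let $0<\epsilon<1/2$. There are effectively computable positive numbers $c_1\ge1$, depending only on $K$, and $c_2,c_3$, depending only on $K$ and $\epsilon$, with the following property. Let $\wp$ be a prime ideal of norm $\Theta^d>c_3$, let $\theta\in K$ be a $\wp$-adic unit and let $n\ge1$. Then $\wp$ contains an element $\pi\ne0$ with $\|\pi\|\le c_1\Theta$. Moreover there are a $\wp$-adic unit $c$, a set $\mathcal V\subseteq\{0,\dots,n-1\}$ with at least $c_2n$ elements, and non-zero $\rho_v\in\mathcal O_K$ such that
$$\rho_v\equiv c\,\theta^v\pmod\wp,\qquad\|\rho_v\|\le\epsilon\Theta\qquad(v\in\mathcal V).$$
\end{lem}

\begin{proof}
Let $\omega_1,\dots,\omega_d$ be an integral basis and put $c_1=\sum\|\omega_j\|$. Two of the numbers $\sum a_j\omega_j$ with integers $0\le a_j\le\Theta$ are congruent modulo $\wp$, and we let $\pi$ be their difference.

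For suitable $c_2$ and $c_3$ there are at least $c_2\Theta^d$ non-zero numbers $\sum a_j\omega_j$ with $|a_j|\le\epsilon\Theta/c_1$. They and their differences have norm less than $\Theta^d$ in absolute value, so they occupy distinct non-zero classes modulo $\wp$. On average over the non-zero classes $c$, at least $c_2n$ of the numbers $c\theta^v$ with $0\le v<n$ lie in these classes.
\end{proof}

\section{Estimates for an interpolation determinant}

Let $n$, $q$ and $R\ge2$ be positive integers, and let $\mathcal V$ be a subset of $\{0,\dots,n-1\}$ with $V\ge2$ elements. Put
$$S=2R,\qquad I=\mathcal V\times\{0,\dots,R-1\},\qquad m=|I|=RV,$$
and write $v_i=v$ when $i=(v,k)\in I$. The letters $s$ and $t$ run over $0,\dots,S-1$. Define
$$w_s=\frac{S-s}q,\qquad w=\sum_sw_s=\frac{R(S+1)}q,\qquad g=\frac{nw}m=\frac{n(S+1)}{qV}.$$
We assume that $g\le1$. Then $q\ge S+1$, so that $w_s<1$ and $w\le R$.

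Let $L$ be an integer which will tend to infinity. In this section the constants implied by $O$ may depend on everything except $L$. Put
$$M=\binom{L+m-1}{m-1},\qquad\Omega=\frac{ML^2}{m(m+1)}.$$
We use the usual notation for multi-indices $y,\nu\in\mathbb Z_{\ge0}^I$, and write $v\cdot y=\sum v_iy_i$.

Given scalars $Z_s$ and vectors $Q_s=(Q_{s,i})_{i\in I}$ we form a matrix $\mathcal M$. Its columns are indexed by the pairs $(x,y)$ with
$$x\in\mathbb Z,\qquad|y|=L,\qquad0\le nx-v\cdot y<gL .$$
These conditions force $0\le x\le L$. Its rows are indexed by the triples $(s,r,\nu)$ with
$$r\ge0,\qquad|\nu|=L-\xi,\qquad\text{where }\ \xi=\lfloor r/w_s\rfloor+1 .$$
The entry in this row and column is
\begin{equation}\label{entry}
\binom xr\binom y\nu Z_s^{x-r}Q_s^{y-\nu},
\end{equation}
read as zero unless $x\ge r$ and $y\ge\nu$. If we identify the column $(x,y)$ with the monomial $Z^xX^y$, then the row $(s,r,\nu)$ sends a polynomial $F(Z,X)$ to the coefficient of $(Z-Z_s)^rX^\nu\tau^\xi$ in $F(Z,X+\tau Q_s)$.

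There are $MwL/m+O(M)$ columns. The number of $\nu$ with $|\nu|=L-\xi$ is $M(1-\xi/L)^{m-1}+O(M/L)$. Comparing sums with integrals we find, on summing over the rows with a given $s$, that
\begin{equation}\label{rows}
\sum1=\frac{Mw_sL}m+O(M),\qquad\sum\xi=w_s\Omega+O(ML),\qquad\sum\nu_i=w_s\Omega+O(ML).
\end{equation}
Similarly
\begin{equation}\label{moments}
\sum_{|y|=L}y_i^2=2\Omega+O(ML),\qquad\sum_{|y|=L}y_iy_j=\Omega+O(ML)\quad(i\ne j).
\end{equation}
In particular the numbers of rows and of columns differ by $O(M)$.

\begin{lem}
Let the $Z_s$ be distinct non-zero complex numbers and let $Q_s\in\mathbb C^I$. Suppose that, for each $v\in\mathcal V$, any $R$ of the $S$ vectors $(Q_{s,(v,k)})_{0\le k<R}$ are linearly independent. Then the columns of $\mathcal M$ are linearly independent.
\end{lem}

\begin{proof}
Let $\mathcal X$ be the smooth projective curve whose function field is generated over $\mathbb C(Z)$ by $u=Z^{1/n}$ and the functions $(Z-Z_s)^{1/(qV)}$. It is Galois over the $Z$-line. We normalize degrees and orders of vanishing on $\mathcal X$ so that they agree with those on the $u$-line.

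Put $T_i=u^{v_i}X_i$. Let $\mathcal E_0$ be the trivial bundle with basis $(T_i)$ on the $u$-line; its sections are linear forms in $X$. Let $\mathcal E$ be the bundle on $\mathcal X$ whose local sections are the forms $\lambda=\sum f_iT_i$ with the following two properties. The $f_i$ are regular, except for poles of order at most $g$ above $\infty$. For each $s$, the value $\lambda(Q_s)$ at $X=Q_s$ vanishes to order at least $w_s$ above $Z_s$. The $u$-line has $n$ points above $Z_s$, so $\deg\mathcal E=mg-nw=0$.

We claim that $\mathcal E$ is semistable. Its maximal destabilizing subbundle $\mathcal F$, of rank $k$ say, is Galois invariant. So the generic fibre of $\mathcal F$ is spanned by forms in $X$ with coefficients in $\mathbb C(Z)$. Let $\mathcal F_0$ be the subbundle of $\mathcal E_0$ spanned generically by the same forms. Let $\mathcal A$ be the set of $s$ such that $\lambda\mapsto\lambda(Q_s)$ vanishes on the fibre of $\mathcal F_0$ at a point above $Z_s$. This condition is the same at all $n$ such points. Hence
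$$\deg\mathcal F\le\deg\mathcal F_0+kg-n\sum_{s\notin\mathcal A}w_s .$$

Now $\mathcal F_0$ lies in the subsheaf $\mathcal E_{\mathcal A}$ of $\mathcal E_0$ defined by requiring $\lambda(Q_s)$ to vanish above $Z_s$ for all $s\in\mathcal A$. By the Birkhoff--Grothendieck theorem $\mathcal E_{\mathcal A}$ is a direct sum of line bundles. Their degrees are integers at most $0$, and the number of degree $0$ is $k_0=\dim H^0(\mathcal E_{\mathcal A})$. A global section is a form $\sum a_iT_i$ with constant $a_i$ such that $\sum a_iu^{v_i}Q_{s,i}=0$ whenever $s\in\mathcal A$ and $u^n=Z_s$. Since $0\le v_i<n$, this says that $\sum_ja_{(v,j)}Q_{s,(v,j)}=0$ for all $v\in\mathcal V$ and $s\in\mathcal A$. Thus $k_0=V\max(0,R-|\mathcal A|)$. Since $\deg\mathcal F_0\le-\max(0,k-k_0)$ and $g\le1$, we obtain
$$\deg\mathcal F\le gk_0-n\sum_{s\notin\mathcal A}w_s .$$
If $|\mathcal A|\ge R$ the right-hand side is at most $0$. Otherwise it equals $\sum_{s\in\mathcal A}(nw_s-gV)$, which is at most $0$ because $gV=n(S+1)/q$. This proves the claim.

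In characteristic zero, tensor powers of a semistable bundle on a curve are semistable \cite[Corollary 6.4.14]{La}, and hence so are symmetric powers. Therefore $\mathrm{Sym}^L\mathcal E$ is semistable of degree $0$, and any section of it which vanishes at a point is zero.

Suppose that $F=\sum a_{x,y}Z^xX^y=\sum a_{x,y}u^{nx-v\cdot y}T^y$ is annihilated by every row. Fix $s$ and choose a basis $\lambda_1,\dots,\lambda_m$ of the constant linear forms in $X$ with $\lambda_1(Q_s)=1$ and $\lambda_j(Q_s)=0$ for $j>1$. The row conditions say that the coefficient of $(Z-Z_s)^r$ in $F$ has degree at most $r/w_s$ in $\lambda_1$. So $F$ is a form with regular coefficients in $(Z-Z_s)^{w_s}\lambda_1,\lambda_2,\dots,\lambda_m$, which is a local basis of $\mathcal E$ above $Z_s$. Also, as a form in $T$, its coefficients are polynomials in $u$ of degree less than $gL$. Hence $F$ is a section of $\mathrm{Sym}^L\mathcal E$ which vanishes above $\infty$, and $F=0$.
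\end{proof}

\begin{lem}
Let the $Z_s$ and $Q_{s,i}$ lie in a discrete valuation ring $\mathcal O$. Let $\mathcal A$ be a non-empty set of indices $s$, and let $e>0$ and $a_s\ge0$ be real numbers. Suppose that there are vectors $B_t$ $(t\in\mathcal A)$, forming part of a basis of $\mathcal O^I$, such that for $s,t\in\mathcal A$
$$\ord(Z_s-Z_t)\ge e,\qquad Q_s=\sum_{j\in\mathcal A}c_{sj}B_j,\qquad\ord c_{st}\ge a_s+e(w_s-w_t).$$
Then every minor $\Delta$ of $\mathcal M$ which uses all the columns satisfies
$$\ord\Delta\ge\Omega\Bigl(\sum_{s\in\mathcal A}a_sw_s+e\sum_{s,t\in\mathcal A,\ s<t}w_sw_t\Bigr)-O(ML).$$
\end{lem}

\begin{proof}
By Laplace's expansion it is enough to prove the bound for minors formed from all but $O(M)$ of the rows with $s\in\mathcal A$. Take coordinates $X'$ with respect to the given basis, those belonging to the $B_t$ being indexed by $t$, and let $Z_*$ be one of the $Z_s$ with $s\in\mathcal A$. Each monomial $Z^xX^y$ is an $\mathcal O$-linear combination of monomials $(Z-Z_*)^jX'^{y'}$ with $|y'|=L$. Each row is an $\mathcal O$-linear combination of the rows, with the same $s$ and $r$, defined in the coordinates $X'$. By the Cauchy--Binet formula we may therefore consider instead minors of the same size in the matrix with rows $(s,r,\nu)$, $s\in\mathcal A$, columns $(j,y)$ and entries
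$$\binom jr(Z_s-Z_*)^{j-r}\binom y\nu\prod_{t\in\mathcal A}c_{st}^{\,y_t-\nu_t}.$$
Here the entry is zero unless $j\ge r$, $y\ge\nu$ and $y-\nu$ is supported on $\mathcal A$.

Write $\langle y\rangle=\sum_{t\in\mathcal A}w_ty_t$. Since $|y-\nu|=\xi$ and $w_s\xi>r$, the order of the entry is at least
$$e(j-r)+(a_s+ew_s)\xi-e\langle y\rangle+e\langle\nu\rangle\ \ge\ e\bigl(j-\langle y\rangle\bigr)+\bigl(a_s\xi+e\langle\nu\rangle\bigr).$$
The first term on the right depends only on the column, and the second only on the row. Put $w'=\sum_{s\in\mathcal A}w_s$. Over any set of columns the sum of the first term is at least the sum of all its negative values. By \eqref{moments} this is
$$-\frac e2\sum_{|y|=L}\langle y\rangle^2+O(ML)=-\frac e2\,\Omega\Bigl(w'^2+\sum_{s\in\mathcal A}w_s^2\Bigr)+O(ML).$$
The second term is $O(L)$. So by \eqref{rows} its sum over all but $O(M)$ of the rows is $\Omega(\sum_{s\in\mathcal A}a_sw_s+ew'^2)+O(ML)$. Adding the two sums gives the result.
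\end{proof}

\begin{lem}
Let $K$ be a number field. There is a number $C$, effectively computable in terms of $K$, with the following property. If $\theta\in K$ is not a root of unity, is a unit at the prime ideal $\wp$ and has order $n$ modulo $\wp$, then
$$\ord_\wp(\theta^n-1)<C\,h(\theta)\log2n .$$
\end{lem}

\begin{proof}
Let $d=[K:\mathbb Q]$, let $\Theta^d$ be the norm of $\wp$ and let $p$ be the prime below $\wp$. Put $q=\ord_\wp(\theta^n-1)$. Liouville's inequality gives $q\log\Theta\le nh(\theta)+\log2$, and $h(\theta)$ exceeds a positive number effectively computable in terms of $d$. So we may assume that $n$ is large in terms of $K$. Note that $p\ge\Theta>n^{1/d}$.

With $c_1$ as in Lemma 4, define $\epsilon$ by
\begin{equation}\label{eps}
\log(1/\epsilon)=40(\log(2c_1)+5),
\end{equation}
and take $\pi$, $c$, $\mathcal V$ and $\rho_v$ from that lemma. Let $R=\lceil\log n\rceil$ and adopt the notation of this section. As $n$ is large, $V\ge2$, $p>S$ and $\log m+2\le S$. We shall derive a contradiction from the assumption
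\begin{equation}\label{assume}
g\max(1,h(\theta))\le1 .
\end{equation}
It will follow that $q<c_2^{-1}(S+1)\max(1,h(\theta))$, which proves the lemma.

Put $Y_{s,(v,k)}=\binom sk\rho_v^{s-k}\pi^k$, read as zero for $k>s$. These numbers lie in $\mathcal O_K$, and
\begin{equation}\label{Hs}
\|Y_{s,i}\|\le H_s:=(2c_1\Theta)^s\epsilon^{\max(0,s-R)}.
\end{equation}
Consider the substitution
\begin{equation}\label{subst}
Z_s=u^{ns},\qquad Q_{s,i}=u^{-sv_i}Y_{s,i}.
\end{equation}
At $u=\theta$ the hypotheses of Lemma 5 hold. Indeed the $Z_s$ are distinct, and $Q_{s,(v,k)}$ is $\binom sk$ times the non-zero factors $(\rho_v\theta^{-v})^s$ and $(\pi/\rho_v)^k$. So there is a minor $\Delta$, using all the columns, which is non-zero at this point. We regard $\Delta$ as a polynomial with integer coefficients in indeterminates $Z_s$ and $Q_{s,i}$, and write $\Delta(u)$ for the result of the substitution \eqref{subst}.

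\smallskip
\emph{Cyclotomic factors.} For $s<t$ apply Lemma 6 to the localization of this polynomial ring at $Z_t-Z_s$. Take $\mathcal A=\{s,t\}$, $B_s=Q_s$, $B_t=Q_t$, $e=1$ and $a_s=a_t=0$. We find non-negative integers $\mu_{st}=\Omega w_sw_t+O(ML)$ such that $\prod_{s<t}(Z_t-Z_s)^{\mu_{st}}$ divides $\Delta$. Hence
$$\Delta(u)=u^a\,\Pi(u)\,G(u),\qquad\Pi(u)=\prod_{s<t}(u^{n(t-s)}-1)^{\mu_{st}},$$
with $a\in\mathbb Z$, $G\in\mathcal O_K[u]$, $G(0)\ne0$ and $G(\theta)\ne0$.

\smallskip
\emph{The degree of $G$.} Up to a power of $u$ which depends only on the row, the entry \eqref{entry} becomes
\begin{equation}\label{entry2}
\binom xr\binom y\nu Y_s^{y-\nu}u^{sj},\qquad j=nx-v\cdot y .
\end{equation}
For each $y$ the values of $j$ fill out a residue class modulo $n$ in $[0,gL)$. So when the columns are ordered by $j$, the $k$-th has $j=nk/M+O(1)$. Let $M_s=Mw_sL/m+O(M)$ be the number of rows of $\Delta$ with index $s$. In the expansion of the determinant, $\sum sj$ is largest when $s$ and $j$ are ordered alike and smallest when they are ordered oppositely. The difference of the two values is $(n/M)\sum_{s<t}(t-s)M_sM_t+O(ML)$. Therefore
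\begin{equation}\label{degall}
\deg(\Pi G)\le\frac{m+1}m\,n\Omega\sum_{s<t}(t-s)w_sw_t+O(ML).
\end{equation}
Subtracting the degree of $\Pi$, and using $\sum_{s<t}(t-s)w_sw_t\le Sw^2/2$, we get
\begin{equation}\label{degG}
\deg G\le\tfrac12\,gSw\,\Omega+O(ML).
\end{equation}

\smallskip
\emph{The coefficients of $G$.} Since $x\le L$ and $r\le\xi$, each of $\binom xr$ and $\binom y\nu$ is at most
$$\exp\bigl(\xi+\xi\log(L/\xi)\bigr)\le\exp(\xi\log m+L/m).$$
The determinant has $\exp(O(ML\log L))$ terms. So by \eqref{rows}, \eqref{Hs} and \eqref{entry2}, in any complex embedding of $K$, the sum of the absolute values of the coefficients of $\Pi G$ is at most
$$\exp\Bigl(\Omega\sum_sw_s\log H_s+2\Omega w(\log m+2)+o(\Omega)\Bigr).$$
Consider the circle $|u|=\exp(1/(nS))$. On it $|u|^{\deg(\Pi G)}\le\exp(\Omega w^2+o(\Omega))$ by \eqref{degall}. Also $|u^{n(t-s)}-1|\ge(t-s)/S$, and
$$\sum_{s<t}w_sw_t\log\frac S{t-s}\le w\,w_0\log\frac{S^S}{S!}\le w\,w_0S\le2w^2 .$$
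Thus $|\Pi(u)|\ge\exp(-2\Omega w^2-o(\Omega))$ on the circle. Recall that $\log m+2\le S$ and $w\le S/2$. By Cauchy's inequality, every coefficient $b$ of $G$ satisfies
\begin{equation}\label{coef}
\|b\|\le\exp\Bigl(\Omega\sum_sw_s\log H_s+\tfrac72Sw\,\Omega+o(\Omega)\Bigr).
\end{equation}

\smallskip
\emph{The order of $G(\theta)$.} Let $\mathcal O_\wp$ be the local ring at $\wp$ and let $\varpi$ be a uniformizer. At $u=\theta$, the number $Q_{s,(v,k)}$ is the coefficient of $\tau^k$ in $(\theta^{-v}\rho_v+\theta^{-v}\pi\tau)^s$. The expression in parentheses is congruent to $c$ modulo $\varpi$. Expanding by the binomial theorem, we find vectors $B_t\in\mathcal O_\wp^I$ such that
$$Q_s=\sum_{t\le s}\binom stc^{s-t}\varpi^tB_t .$$
Replace the coordinates of the $B_t$ by indeterminates, and localize the resulting polynomial ring over $\mathcal O_\wp$ at $\varpi$. Since $S\le m$, the $B_t$ are then part of a basis. Lemma 6 applies with all the indices $s$, with $e=q$ and with $a_s=s$, because $s+q(w_s-w_t)=t$. The divisibility which it gives holds coefficient by coefficient, so it persists when the $B_t$ are given their original values. Hence
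$$\ord_\wp\Delta(\theta)\ge\Omega\Bigl(\sum_ssw_s+q\sum_{s<t}w_sw_t\Bigr)-O(ML).$$
As $p>S$, each $\theta^{n(t-s)}-1$ has order exactly $q$. So $\ord_\wp\Pi(\theta)=q\sum\mu_{st}$, and
\begin{equation}\label{ordG}
\ord_\wp G(\theta)\ge\Omega\sum_ssw_s-O(ML).
\end{equation}

\smallskip
\emph{Conclusion.} Since $G(\theta)\ne0$ and $G$ has integral coefficients,
$$\ord_\wp G(\theta)\log\Theta\le h(G(\theta))\le h(\theta)\deg G+\log\max_b\|b\|+\log(1+\deg G).$$
Insert \eqref{assume}, \eqref{degG}, \eqref{coef} and \eqref{ordG}, divide by $\Omega$ and let $L\to\infty$. We obtain $\sum sw_s\log\Theta\le\sum w_s\log H_s+4Sw$. By \eqref{Hs} the terms in $\log\Theta$ cancel, leaving
$$\log(1/\epsilon)\sum_{s>R}(s-R)w_s\le(\log(2c_1)+4)Sw .$$
The sum on the left is $(R^3-R)/(6q)\ge R^3/(8q)$, while $Sw\le5R^3/q$. This contradicts \eqref{eps}.
\end{proof}

\section{Further preliminaries}

In this section the implied constants may depend on $\alpha$ and $\beta$. The first lemma and its proof are due to Jaswal \cite[\S\S4--6]{J}, who credits the underlying principle to Matsusaka and Bachmann. We include the argument in the form that we need.

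\begin{lem}
If $Y$ is a large integer and $E$ is an integer with $2\le E\le Y^{1/4}$, then
$$\sum_{Y<p\le2Y,\ q_p\ge E}\log p\ll Y\Bigl(\frac{\log E}E\Bigr)^{1/2}.$$
\end{lem}

\begin{proof}
We may restrict the sum to primes with a given value $\chi$ of $\chi_p$. Put
$$H=\lceil(E\log E)^{1/2}\rceil+4,\qquad k=\lfloor4Y/H\rfloor-2,\qquad\Lambda=\mathrm{lcm}(1,\dots,k).$$
Then $4Y-3H\le Hk\le4Y-2H$ and $k\le Y$. For $0\le l<kE$ write $l=l_1k+l_0$ with $0\le l_0<k$, and let $G_l(x)=\binom xk^{l_1}\binom x{l_0}$. This is Matveev's polynomial of degree $l$. For $1\le j\le k$ we have
$$\binom{\Lambda U}j=\frac{\Lambda U}j\prod_{0<i<j}\Bigl(\frac{\Lambda U}i-1\Bigr)\in\mathbb Z[U].$$
So $G_l(x+\Lambda U)\in\mathbb Z[U]$ for integers $x$, by Vandermonde's identity. If $|x|\le2Y$ and $t<E$, the coefficient $G_{l,t}(x)$ of $U^t$ satisfies, by Cauchy's inequality,
$$|G_{l,t}(x)|\le\Lambda^E\binom{2Y+k}k^E\le\exp(O(kE\log H)).$$

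Let $i(x)=x$ for $x\le0$ and $i(x)=x-\chi$ for $x>0$. Consider the matrix with entries $\gamma^{b\,i(x)}G_{l,t}(x)$. Its rows are the pairs $(x,t)$ with $-2Y<x\le2Y$ and $0\le t<E$. Its columns are the pairs $(b,l)$ with $0\le b<H$ and $0\le l<kE$.

A relation among the columns gives non-zero polynomials $F_b$ of degree less than $kE$, for $H'\le H$ values of $b$, such that $\sum_b\gamma^{b\,i(x)}F_b(z)$ vanishes to order $E$ at $z=x$ for every $x$. The determinant of the $\gamma^{bj}F_b(z+j)$, with $0\le j<H'$, is a polynomial in $z$ of degree less than $(4Y-2H)E$. It is non-zero, since its leading coefficient is a non-zero multiple of a Vandermonde determinant. But it vanishes to order $E$ at each $x$ for which $x,\dots,x+H'-1$ all lie in $(-2Y,0]$ or all lie in $(0,2Y]$, and there are more than $4Y-2H$ such $x$. So there is no relation, and there is a non-zero minor $\Delta$ which uses all the columns and omits at most $3HE$ rows.

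Let $p$ be one of our primes and let $0<x\le Y$. Then $i(x)-i(x-p)=p-\chi$, and $\gamma^{p-\chi}\equiv1\pmod{p^E}$. By Taylor's formula the row $(x,t)$ is congruent modulo $p^{E-t}$ to the sum, over $t\le t'<E$, of $\binom{t'}t(p/\Lambda)^{t'-t}$ times the row $(x-p,t')$. For at least $Y-3HE\ge Y/2$ values of $x$, all the rows at $x$ and at $x-p$ occur in $\Delta$. So $\Delta$ has order at least $YE^2/4$ at each prime ideal above $p$. Expanding $\Delta$ as a Laurent polynomial in $\gamma$, we conclude that
$$\frac{YE^2}4\sum_p\log p\le h(\Delta)\ll YE\,(HY+kE\log H).$$
The lemma follows from the choice of $H$.
\end{proof}

\begin{lem}
For large $X$ we have $\sum_{p\le X}q_p\log p\ll X(\log X\log\log X)^{1/2}$.
\end{lem}

\begin{proof}
By Lemma 7, $q_p\ll\log Y$ for $Y<p\le2Y$. Sum the bound of Lemma 8 over $2\le E\ll\log Y$, use Chebyshev's estimate for $E=1$, and let $Y$ run over the powers of $2$ below $X$.
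\end{proof}

In the next two lemmas $N$ is a large integer, $N^{3/2}\le X\le N^3$, and $\mathcal P$ is the set of regular primes $p\le X$ with $N<n_p\le2N$. For $p\in\mathcal P$ write $p-\chi_p=k_pn_p$. Then $p\ge N$ and $k_p\le2X/N$. As usual, $\omega(n)$ is the number of distinct prime factors of $n$. We use the standard estimate \cite[Chapter II.5]{T}
\begin{equation}\label{SD}
\sum_{N<n\le2N}\nu^{\omega(n)}\Bigl(\frac n{\varphi(n)}\Bigr)^j\asymp_\nu N(\log N)^{\nu-1}\qquad(\nu\ge1,\ j=0,1,2).
\end{equation}

\begin{lem}
For each $\varepsilon>0$ there is an integer $\nu\ge2$, depending only on $\varepsilon$, such that
$$\sum_{p\in\mathcal P}\nu^{\omega(n_p)}\log p\ll_\varepsilon X(\log N)^{\nu-2+\varepsilon/2}.$$
\end{lem}

\begin{proof}
Choose $0<\kappa<1$ with $\kappa+\kappa\log(1/\kappa)\le\varepsilon/2$. Put $\nu=\lceil\exp(1/\kappa)\rceil$ and $J=\kappa\log\log N$. Let $j_p$ be the number of primes which divide $k_p$ but not $n_p$. Considering the cases $j_p\le J$ and $j_p>J$, we see that
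\begin{equation}\label{split}
\nu^{\omega(n_p)}\le\kappa^{-J}\nu^{\omega(n_p)}\kappa^{j_p}+\nu^{-J}\nu^{\omega(p-\chi_p)}.
\end{equation}

Fix $n=n_p$ and $\chi=\chi_p$. Apply Lemma 3 with $y=2X/N$, taking $F(\ell^j)$ to be $1$ if $\ell\mid n$ and $\kappa$ otherwise. The sum of $\kappa^{j_p}$ over the primes concerned is $\ll(n/\varphi(n))^2(X/N)(\log N)^{\kappa-2}$. So by \eqref{SD} the first term in \eqref{split} contributes $\ll X(\log N)^{\nu-3+\varepsilon/2}$ in all.

For the second term apply Lemma 3 with $n=1$, $y=X+1$ and $F=\nu^\omega$. Since $\nu^{-J}\le1/\log N$, this term contributes $\ll X(\log N)^{\nu-3}$. Finally $\log p\le3\log N$.
\end{proof}

The last lemma follows Hooley's treatment of Artin's conjecture \cite{Ho}.

\begin{lem}
Hypothesis Z implies that $\sum_{p\in\mathcal P}\log p\ll_\vartheta X\log\log N/\log N$.
\end{lem}

\begin{proof}
For a large prime $\ell$ let $K_\ell$ be the field generated by the numbers $\delta+\delta^{-1}$ with $\delta^\ell=\gamma$. It is the splitting field over $\mathbb Q$ of $C_\ell(z)-\gamma-\gamma^{-1}$, where $C_\ell\in\mathbb Z[z]$ is defined by $C_\ell(z+z^{-1})=z^\ell+z^{-\ell}$. The field generated by all the $\delta$ has degree at most $4$ over $K_\ell$. Its degree over $\mathbb Q$ is divisible by $\ell(\ell-1)$, since $\gamma$ is not an $\ell$-th power in $\mathbb Q(\gamma)$. So $d_\ell=[K_\ell:\mathbb Q]\asymp\ell^2$. Only primes dividing $\ell D\alpha\beta$ ramify in $K_\ell$. Hence the logarithm of its absolute discriminant is $O(d_\ell\log\ell)$, by \cite[Proposition 6]{Se}.

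Suppose that $p\in\mathcal P$ and $\ell\mid k_p$. Then the reduction of $\gamma$ has $\ell$ distinct $\ell$-th roots $\delta$ in the subgroup of order $p-\chi_p$ of $\mathbb F_{p^2}^\times$. The elements $\delta+\delta^{-1}$ lie in $\mathbb F_p$, and they are distinct since $n_p>2$. By Hensel's lemma, $p$ splits completely in $K_\ell$.

We may suppose that $\vartheta\ge1/2$. Put $\sigma=(1+\vartheta)/2$ and let $\zeta_\ell$ be the zeta function of $K_\ell$. By Hypothesis Z and Lemmas 5.4 and 5.6 of \cite{LO}, we have $\zeta_\ell'/\zeta_\ell(\sigma+it)\ll d_\ell\log(\ell(|t|+2))$. Move the integral of $-\zeta_\ell'/\zeta_\ell(s)\,\Gamma(s)X^s$ from $\mathrm{Re}\,s=2$ to $\mathrm{Re}\,s=\sigma$, and retain in the Dirichlet series only the primes which split completely. This gives
$$d_\ell\sum_{p\text{ splits in }K_\ell}\exp(-p/X)\log p\le X+O(d_\ell X^\sigma\log\ell).$$
Put $\eta=(1-\sigma)/2$. Summing over $(\log X)^2<\ell\le X^\eta$, we see that the primes $p\in\mathcal P$ for which $k_p$ has a prime factor in this range contribute $O(X/(\log X)^2)$.

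For the other primes apply Lemma 3 with $y=2X/N$, where $F$ is the indicator function of the integers with no prime factor in that range. For given $n=n_p$ and $\chi_p$, their number is $\ll(n/\varphi(n))(X/N)\log\log N/(\log N)^2$. The result follows from \eqref{SD}.
\end{proof}

\section{Proof of Theorem 1}

By Lemmas 1 and 7 and the bound $h(\gamma)\le\log|\alpha|$, there are positive numbers $c_4$ and $c_5$, effectively computable in terms of $D$, such that
\begin{equation}\label{rad}
\sum_{n_p=n}\log p\ge c_4\frac{\varphi(n)}{\log n}\qquad(n>c_5).
\end{equation}
The primes in this sum are at most $P_n$ and are congruent to $\pm1$ modulo $n$. Put $X=\max(P_n,n^{3/2})$. By Lemma 2 the sum is at most $18X/\varphi(n)$, so $X\ge c_4\varphi(n)^2/(18\log n)$. For large $n$ this exceeds $n^{3/2}$. Then $X=P_n$, and (iii) is proved.

For (i) put $\psi(N)=(\log N\log\log N)^{1/2}$. Fix $0<\delta<1$, let $N$ be large and put $X=\delta^2N^2/\psi(N)$. By \eqref{SD}, only $O(\delta N)$ integers $n\in(N,2N]$ have $\varphi(n)<\delta n$. Let $\mathcal B$ be the set of $n\in(N,2N]$ with $\varphi(n)\ge\delta n$ and $P_n\le X$. A prime $p$ occurs in \eqref{demand} for only one $n$. So summing over $\mathcal B$ and using Lemma 9 gives
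\begin{equation}\label{bad}
\delta N|\mathcal B|\ll X\psi(N).
\end{equation}
Hence $P_n>X$ for all but $O(\delta N)$ of the integers $n\in(N,2N]$, with an implied constant independent of $\delta$. For large $N$ we have $X>n^2/(f(n)\psi(n))$ throughout this interval. So the exceptions to (i) have upper density $O(\delta)$ for every $\delta$, which proves (i).

For (ii) take $\nu$ from Lemma 10 and put $N=\lfloor x/2\rfloor$. Give each $n\in(N,2N]$ the weight $\nu^{\omega(n)}$. By \eqref{SD} the total weight is $W\asymp N(\log N)^{\nu-1}$, and we can fix $\delta>0$ so that the integers with $\varphi(n)<\delta n$ have weight at most $W/4$. Let $X=8N^2(\log N)^{-\varepsilon}$ and define $\mathcal B$ as before. By \eqref{rad} and Lemma 10,
\begin{equation}\label{badweight}
\frac{\delta N}{\log N}\sum_{n\in\mathcal B}\nu^{\omega(n)}\ll X(\log N)^{\nu-2+\varepsilon/2}.
\end{equation}
So $\mathcal B$ has weight $o(W)$, and the integers with $P_n>X$ have weight at least $W/2$. By the Cauchy--Schwarz inequality and \eqref{SD} with $\nu^2$ in place of $\nu$, their number is $\gg N(\log N)^{-(\nu-1)^2}$. They all satisfy \eqref{many}, so (ii) holds with $A=\nu^2$.

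\section{Proof of Theorem 2}

Assume Hypothesis Z. Summing \eqref{rad} over $\mathcal B$ and applying Lemma 11, we obtain \eqref{bad} with $\psi(N)=\log\log N$. Part (i) follows as above.

Now assume the $abc$ conjecture and apply it to the identity
$$(\alpha^n+\beta^n)^2-(\alpha^n-\beta^n)^2=4(\alpha\beta)^n .$$
The three terms are non-zero integers whose greatest common divisor divides $4$, and one of the first two has absolute value at least $|\alpha|^{2n}$. The first is a square or $(\alpha+\beta)^2$ times a square, so its radical is $O(|\alpha|^n)$. The second is a bounded multiple of $\tilde u_n^2$, and the third has bounded radical. Hence the radical of $\tilde u_n$ is at least $|\alpha|^{n-o(n)}$. Since $\tilde u_n=O(|\alpha|^n)$, Lemma 1 gives $\sum_{n_p=n}(q_p-1)\log p=o(n)$.

So for fixed $\delta$, and for large $n$ with $\varphi(n)\ge\delta n$, \eqref{demand} shows that \eqref{rad} may be replaced by
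$$\sum_{n_p=n}\log p\ge\tfrac14\varphi(n)\log|\alpha| .$$
This removes the factor $1/\log N$ from \eqref{badweight}, and we may take $X=8N^2(\log N)^{1-\varepsilon}$ there. Under Hypothesis Z it also gives \eqref{bad} with $\psi(N)=\log\log N/\log N$, by Lemma 11. Both assertions of (ii) follow.

\section{Proof of Theorem 3}

Let $p\nmid ab$ and let $n$ be the order of $a/b$ modulo $p$. Since $(p-1)/n$ is prime to $p$,
$$\ord_p(a^{p-1}-b^{p-1})=\ord_p((a/b)^n-1).$$
As $h(a/b)\le\log a$ and $2n\le p^2$, Lemma 7 with $K=\mathbb Q$ gives \eqref{point}. Lemma 9 with $\gamma=a/b$ gives \eqref{mean}, because only finitely many primes are not regular.

\end{document}
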